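\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\im}{\operatorname{Im}}

\title{Contact Structures, Reeb Flows, and Topological Equivalence in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a contact structure on a closed 3-manifold is determined by the topological orbit structure of any one of its Reeb flows: an orientation-preserving homeomorphism which takes the orbits of one Reeb flow to those of another is isotopic to a contactomorphism. This was known for Anosov Reeb flows. We make no assumption on the dynamics.

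The main step is a global form of Colin's stability theorem: every positive contact structure transverse to a Reeb field of $\xi$ is isotopic to $\xi$. Both results rest on the idea of Oertel and \'Swi\c atkowski that a contact structure can be cut open along discs and reglued without changing its isotopy class.
\end{abstract}

\section{Introduction}\label{Introduction}

Our 3-manifolds are smooth, closed, connected and oriented. Vector fields on them are smooth and nowhere zero. Contact structures are smooth, cooriented and positive, so they have the form $\xi=\ker\alpha$ with $\alpha\wedge d\alpha>0$.

\begin{defn}
A vector field $X$ is {\it transverse} to $\xi=\ker\alpha$ if $\alpha(X)>0$. It is a {\it Reeb field} of $\xi$ if $\alpha(X)=1$ and $i_Xd\alpha=0$ for some choice of $\alpha$. An {\it orbit equivalence} from $(M_0,X_0)$ to $(M_1,X_1)$ is an orientation-preserving homeomorphism $M_0\to M_1$ which takes oriented orbits of $X_0$ to oriented orbits of $X_1$.
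\end{defn}

Much of contact topology extracts information about a contact structure from the orbits of a Reeb field. One may therefore ask whether the orbits determine the contact structure. Up to smooth equivalence they do. If two contact forms have positively proportional Reeb fields, then their convex combinations are contact forms, and Gray's Theorem applies. But the usual notion of equivalence for flows is topological, and an orbit equivalence need not respect plane fields, periods or invariant volumes.

For Anosov Reeb flows, orbit equivalence is known to determine the contact structure; see the work of Barthelm\'e and Mann \cite{BM}, with its appendix written jointly with Bowden. Closely related are Marty's study \cite{Ma} of these flows through Birkhoff sections, and the topological invariance theorems of Bowden and Massoni \cite{BoM} for taut foliations. To our knowledge the question has remained open for general Reeb flows. We answer it as follows.

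\begin{thm}\label{InvarianceThm} {\bf Topological Invariance Theorem.}
For $j=0,1$ let $R_j$ be a Reeb field of a contact structure $\xi_j$ on $M_j$. Every orbit equivalence from $(M_0,R_0)$ to $(M_1,R_1)$ is isotopic to a contactomorphism from $(M_0,\xi_0)$ to $(M_1,\xi_1)$.
\end{thm}

Thus tightness, fillability, Giroux torsion and all other invariants of contact structures are topological invariants of 3-dimensional Reeb flows. The flows may be degenerate and the contact structures may be overtwisted.

The proof has two halves. The first is a statement about smooth objects.

\begin{thm}\label{TransversalityThm} {\bf Transversality Theorem.}
Let $R$ be a Reeb field of a contact structure $\xi$ on $M$. Every contact structure transverse to $R$ is isotopic to $\xi$.
\end{thm}

Colin \cite{Co} proved that $\xi$ has some $C^0$-neighborhood in which all contact structures are isotopic. Theorem \ref{TransversalityThm} gives an explicit neighborhood, whose size is optimal in a sense explained in Section \ref{Consequences}.

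The second half says that the set of contact structures transverse to a flow, taken up to isotopy, is a topological invariant of the flow.

\begin{thm}\label{TransferThm}
Let $h$ be an orbit equivalence from $(M,X)$ to $(M_1,X_1)$, and let $\xi$ be a contact structure transverse to $X$. Then $h$ is isotopic to a diffeomorphism which takes $\xi$ to a contact structure transverse to $X_1$.
\end{thm}

Theorem \ref{InvarianceThm} follows at once. By Theorem \ref{TransferThm}, $h$ is isotopic to a diffeomorphism $g$ with $g_*\xi_0$ transverse to $R_1$. By Theorem \ref{TransversalityThm}, $g_*\xi_0$ is isotopic to $\xi_1$. Notice that it is enough for $R_0$ to be transverse to $\xi_0$.

\medskip
Our method comes from Oertel and \'Swi\c atkowski \cite{OS}. Given a flow transverse to $\xi$, they flatten $\xi$ until it has integral discs which cut every orbit into intervals. Splitting along the discs gives a fibered neighborhood of a branched surface carrying $\xi$. They prove that $\xi$ is recovered, up to isotopy, no matter how the two sides of each disc are glued back together. They use this freedom to turn a {\it pseudo-transversal} knot, which follows the flow except for arbitrary braiding at the discs, into a transverse knot. If such a knot violates the Bennequin inequality, then every contact structure carried by the branched surface is overtwisted.

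We use the freedom of regluing twice. For Theorem \ref{TransferThm}, we smooth $h$ on the split manifold and absorb the resulting error in the gluing maps. For Theorem \ref{TransversalityThm}, we choose the gluing maps so that the reglued Reeb flow is transverse to the pages of an open book. The binding is then a pseudo-transversal link for which the Bennequin inequality is an {\it equality}, and a theorem of Etnyre and Van Horn-Morris \cite{EV} identifies the contact structure.

Sections \ref{Charts} and \ref{Splitting} develop the part of the technique of \cite{OS} that we need. The open book is constructed in Section \ref{OpenBooks}. Theorems \ref{TransversalityThm} and \ref{TransferThm} are proved in Sections \ref{Transversality} and \ref{Smoothing}, and Section \ref{Consequences} contains two corollaries and an example. We do not know whether a homeomorphism matching the orbits of two Reeb flows must preserve the contact orientations. We have made this part of the definition of orbit equivalence.

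\section{Cylinder charts and regluing}\label{Charts}

Write $D(a)\subset\R^2$ for the closed disc of radius $a$, with polar coordinates $(r,\varphi)$. The following is a closed version of the charts in \cite[Section 2]{OS}.

\begin{defn}
Let $\xi$ be transverse to $X$. A {\it cylinder chart} for $(X,\xi)$ is an orientation-preserving embedding of $D(3)\times[-2,2]$ in $M$, with last coordinate $z$, in which $X$ is a positive multiple of $\partial_z$ and the horizontal radii are tangent to $\xi$. A {\it complete system} is a finite family of disjoint cylinder charts $Q_i$ such that every half-orbit of $X$ meets one of the discs $D(1/2)\times\{0\}\subset Q_i$.
\end{defn}

In a cylinder chart $\xi=\ker(dz+f\,d\varphi)$, where $f/r^2$ is smooth. The function $f$ is the {\it slope function}. The contact condition says that $r^{-1}\partial f/\partial r>0$, including on the axis. In particular $f/r^2>0$.

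\begin{lemma}\label{ChartLemma}
Let $\xi$ and $\xi'$ be transverse to $X$. There are complete systems for $(X,\xi)$ with charts of arbitrarily small diameter. They can be chosen to be complete systems for $(X,\xi'')$ as well, where $\xi''$ is transverse to $X$ and isotopic to $\xi'$.
\end{lemma}

\begin{proof}
First choose finitely many disjoint transverse discs meeting every half-orbit. To do so, cover $M$ by finitely many compact flow boxes and treat them in turn. Each vertical segment of the current box meets the earlier discs in a finite set, so it crosses the interior of a small horizontal disc disjoint from them. Finitely many such discs, placed at different heights, meet all the vertical segments of the box.

Thicken the discs to disjoint, positively oriented flow boxes $D(2)\times(-a,a)$, with coordinates $(q,t)$ and $X=\partial_t$, so that the original discs are the sets $D(1)\times\{0\}$. We work in one of these boxes.

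For small $\rho>0$, consider the points $p\in\frac\rho2\Z^2$ with $|p|\le1+\rho$. The discs of radius $\rho/2$ about them cover $D(1)$. These points fall into 400 classes modulo $10\rho\Z^2$. Assign to each class a height $t(p)\in(-a/2,a/2)$, with different heights at least $a/500$ apart. Then the cylinders
$$Z_p=\{|q-p|<4\rho,\ |t-t(p)|<a/1000\}$$
are disjoint.

For $(x,z)\in D(3)\times[-2,2]$, lift the straight segment from $p$ to $p+\rho x$ to a curve tangent to $\xi$ which starts at height $t(p)+\rho z$. Let $\zeta(x,z)$ be its final height. We have $\zeta-t(p)=O(\rho)$ uniformly. So for small $\rho$ the map $(x,z)\mapsto(p+\rho x,\zeta(x,z))$ is a cylinder chart of diameter $O(\rho)$ contained in $Z_p$. These charts form a complete system.

Define $\zeta'$ in the same way using $\xi'$. The embeddings $(p+\rho x,(1-s)\zeta'+s\zeta)$, $0\le s\le1$, form an isotopy in $Z_p$ with vertical velocity. Extend the velocity to a time-dependent multiple of $\partial_t$ supported in $Z_p$. The resulting isotopy of $M$ preserves every oriented orbit, and it takes $\xi'$ to the required $\xi''$.
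\end{proof}

\begin{defn}
Given a complete system, a {\it regluing} of $X$ is a vector field $Y$ which equals $X$ outside the sets $D(1)\times[-1,1]\subset Q_i$ and satisfies $dz(Y)>0$ on each $Q_i$.
\end{defn}

There is no bound on the horizontal part of $Y$. The next lemma is the form in which we use the main idea of \cite{OS}; compare Theorem 1.10 and Lemma 10.2 there.

\begin{lemma}\label{RegluingLemma}
Let $Y$ be a regluing of $X$ with respect to a complete system for $(X,\xi)$. Then $\xi$ is isotopic to a contact structure transverse to $Y$.
\end{lemma}

\begin{proof}
Let $a(r)$ be nonincreasing, equal to 1 for $r\le2$ and to 0 near $r=3$. Let $b(z)\in[0,1]$ be equal to 1 for $|z|\le1$ and to 0 near $z=\pm2$. In each chart replace the slope function by
$$f_s=\bigl(1-s\,a(r)b(z)\bigr)f,\qquad 0\le s<1.$$
Since $\partial_rf_s=(1-sab)\partial_rf-sa'bf$, this defines a path of contact structures $\xi_s$ transverse to $X$. They are isotopic by Gray's Theorem. On $D(1)\times[-1,1]$ the planes $\xi_s$ converge to $\ker dz$ as $s\to1$. Hence $\xi_s$ is transverse to $Y$ for $s$ close to 1.
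\end{proof}

\section{Splitting along discs}\label{Splitting}

Fix a complete system for $(X,\xi)$. In the level $z=0$ of $Q_i$ choose a disc $S_i$ whose boundary is a small perturbation of the circle $r=3/4$, and let $S=\bigcup S_i$. Since $f>0$ on that circle, the oriented boundary $\partial S$ is positively transverse to $\xi$.

The points of $\intr S$ cut the orbits of $X$ into arcs of bounded length, which we call {\it segments}. A segment starts on the upper side of $\intr S$ and ends on the lower side of $\intr S$. We call it {\it singular} if it meets $\partial S$, and {\it double} if it meets $\partial S$ twice.

We choose $\partial S$ in general position. Then no segment meets $\partial S$ three times, and there are finitely many double segments. Moreover, the two arcs of $\partial S$ met by a double segment cross transversely when one is projected to the level of the other along the flow.

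Let $\Gamma\subset S$ be the union of $\partial S$ and the initial points of all singular segments. This is a finite graph with smooth edges and circles, each of which is carried into $\partial S$ by a smooth holonomy map. The components of $S-\Gamma$ are the {\it sectors}. The segments starting in a sector $P$ vary smoothly and form a product $P\times[0,1]$. A segment starting near the frontier of $P$ runs close to part of a singular segment and comes close to $\partial S$.

Let $V$ be the result of cutting $M$ along $S$. In the language of \cite{OS}, $V$ is a fibered neighborhood of a branched surface, and the segments are its fibers. A {\it smooth function on $V$} is a smooth function $F$ on $M-S'$, for some compact $S'\subset\intr S$, which extends smoothly to $S$ from each side. We write $F^+$ and $F^-$ for its values on the upper and lower sides of $S$. They agree near $\partial S$.

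Both of our constructions on $V$ proceed in the same order: first near the double segments, then near the other singular segments, and finally over the sectors.

\section{Open books with pseudo-transversal binding}\label{OpenBooks}

An open book consists of a binding $L\subset M$ and a fibration $\theta:M-L\to\R/2\pi\Z$, standard near $L$. The closures of the fibers are the pages.

\begin{defn}\label{AdaptedDef}
A vector field $Y$ is {\it adapted} to $(L,\theta)$ if:
\begin{enumerate}
\item[(1)] $d\theta(Y)>0$ on $M-L$;
\item[(2)] for some positive volume form $\nu$, the 2-form $\omega_Y=i_Y\nu$ is exact;
\item[(3)] each component of $L$ is the core of a solid torus $D(r_0)\times\R/\Z$, with positively oriented coordinates $(r,\varphi,z)$, in which $Y$ is a positive multiple of $\partial_z$,
$$\omega_Y=r\,dr\wedge d\varphi,\qquad\theta=\varphi+2\pi nz,$$
where $n$ is a positive integer.
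\end{enumerate}
\end{defn}

By (3), $Y$ orients $L$ as the boundary of a page.

\begin{proposition}\label{OpenBookProp}
Let $R$ be a Reeb field of $\xi$. For every complete system for $(R,\xi)$, some regluing of $R$ is adapted to an open book.
\end{proposition}

Let $\alpha$ be the contact form of $R$ and put $\omega=d\alpha$. This form is invariant under holonomy, and it restricts to a positive area form on $S$. Giroux and Mohsen \cite{Gi02} construct open books from functions which approximately solve $RF=ikF$. On the split manifold this equation can be solved exactly, and no analytic estimates are needed.

\begin{lemma}\label{FunctionLemma}
For large $k$ there is a smooth function $F:V\to\C$ with $RF=ikF$ such that:
\begin{enumerate}
\item[(1)] $F\ne0$ on $\partial S$, and $\arg F$ has positive derivative along $\partial S$;
\item[(2)] each zero of $F^+$ or $F^-$ is the center of coordinates $(x_1,x_2)$ on $S$ in which $\omega=dx_1\wedge dx_2$ and the function is $x_1+ix_2$ times a nowhere zero smooth function. The coordinates at the two ends of a segment of zeros correspond under the flow.
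\end{enumerate}
\end{lemma}

\begin{proof}
A solution near a segment is determined by its germ on a transversal at any point of the segment. Where a solution is nonzero, the 1-form
$$\sigma=d\arg F-k\alpha$$
vanishes on $R$ and is invariant under the flow. So $\sigma$ is invariant under holonomy.

{\it Double segments.} Suppose that a segment meets $\partial S$ at $p$ and later at $p'$. Let $\Pi$ be the holonomy from the level of $p$ to the level of $p'$, and let $\tau$ be its travel time, so that $\Pi^*\alpha=\alpha+d\tau$. The curves $\partial S$ and $\Pi^{-1}(\partial S)$ cross transversely at $p$. Hence there is a real function $v$ near $p$ with $dv=\alpha$ along both of them. Put $F=e^{ikv}$ near $p$, and define $F$ near $p'$ by $F\circ\Pi=e^{ik(v+\tau)}$. These two germs belong to the same solution, and $\sigma$ vanishes along $\partial S$ on neighborhoods of $p$ and $p'$ which do not depend on $k$.

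{\it Singular segments.} Extend $F$ over the remaining arcs and circles of $\partial S$ with $|F|=1$. The total change of $\arg F$ along each of them is prescribed only modulo $2\pi$. So we can keep $\sigma|_{\partial S}$ bounded independently of $k$. Since $\alpha>0$ along $\partial S$, condition (1) holds for large $k$.

Extend $F$ without zeros to a neighborhood of $\partial S$ in the levels $z=0$, keeping the germs already chosen. Transport it by the flow to a neighborhood in $V$ of the singular segments. This is consistent because the germs match on double segments. Now $F^+$ is defined and nonzero near $\Gamma$, and by holonomy invariance $\sigma$ is bounded along $\Gamma$ independently of $k$.

{\it Sectors.} By Stokes' theorem, the total winding number of $F^+$ along the oriented boundary of a sector $P$ is
$$\frac1{2\pi}\int_{\partial P}(k\alpha+\sigma)=\frac k{2\pi}\int_P\omega+O(1).$$
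There are finitely many sectors, so all these integers are positive for large $k$. Choose that many points in $P$, and near each of them put $F^+=x_1+ix_2$ in coordinates with $\omega=dx_1\wedge dx_2$. The rest of $P$ is connected and the total winding number on its boundary is zero. Hence $F^+$ extends over it without zeros.

Transport $F^+$ along the segments starting in $P$. Near the singular segments this agrees with the solution already constructed, so $F$ is smooth on $V$. Transporting the coordinates as well gives (2).
\end{proof}

The next lemma chooses the gluing maps.

\begin{lemma}\label{TwistLemma}
For each $i$ there are an area-preserving diffeomorphism $\psi$ of $S_i$ and a smooth function $w:S_i\to\C$, with $\psi=\mathrm{id}$ and $w=0$ near $\partial S_i$, such that
$$F^+\circ\psi=e^wF^-,\qquad \im w\ge0.$$
\end{lemma}

\begin{proof}
Choose a collar $A$ of $\partial S_i$ with coordinates $(s,u)$, $u\in\R/\Z$, such that $\omega=ds\wedge du$ and $\partial_u$ orients the boundary. If $A$ is thin, then on $A$ we have $F^+=F^-\ne0$ and $\partial_u\arg F^\pm>0$. Let $N>0$ be the winding number of $F^\pm$ along $\partial S_i$. All zeros are positive, so each of $F^+$ and $F^-$ has exactly $N$ zeros in $S_i$.

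Choose an area-preserving diffeomorphism $\psi_0$, supported in $S_i-A$, which takes the zeros of $F^-$ to those of $F^+$ and matches the coordinates of Lemma \ref{FunctionLemma}(2) near them. Then $(F^+\circ\psi_0)/F^-$ extends to a nowhere zero smooth function which equals 1 on $A$. Write it as $e^{w_0}$ with $w_0=0$ on $A$.

Let $\chi(s)\in[0,1]$ be 0 near $\partial S_i$ and 1 near the inner edge of $A$. Define the twist $T(s,u)=(s,u+\chi(s))$, extended by the identity, and put $\psi=\psi_0T^m$ with $m>0$. Then $F^+\circ\psi=e^wF^-$ for a unique smooth $w$ vanishing near $\partial S_i$.

On $A$, the number $\im w$ is the change of $\arg F^+$ along a positively directed arc of length $m\chi(s)$, so it is nonnegative. On $S_i-A$ we have $w=w_0+2\pi imN$. So $\im w\ge0$ everywhere once $m$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{OpenBookProp}]
We work in $S_i\times[-1,1]\subset Q_i$, with coordinates $(x,z)$. Here $R=c\,\partial_z$ with $c>0$, and $\omega$ is pulled back from $S_i$. Let $t(x,z)$ be the Reeb time from $(x,0)$ to $(x,z)$. Then $F=e^{ikt(x,z)}F^\pm(x)$ for $\pm z>0$.

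By Smale's theorem \cite{Sm} and Moser's argument, there is an area-preserving isotopy $\psi_z$, supported in $\intr S_i$, which equals the identity near $z=-1$ and $\psi$ near $z=1$. Its velocity $v_z$ satisfies $i_{v_z}\omega=dH_z$ for a function $H$ supported in the interior of $S_i\times[-1,1]$. Put
$$Y=c\,(\partial_z+v_z),\qquad\omega_Y=d(\alpha+H\,dz)$$
in these sets, and $Y=R$, $\omega_Y=\omega$ elsewhere. Then $Y$ is a regluing of $R$. We have $i_Y\omega_Y=0$, and $dz\wedge\omega_Y=dz\wedge\omega>0$ in the charts. This gives condition (2) of Definition \ref{AdaptedDef}.

Choose a smooth function $E:S_i\times[-1,1]\to\C$ with $\partial_z\im E>0$ such that
$$E=ikt(x,z)\ \text{ near $z=-1$ and near $\partial S_i$},\qquad
E=ikt(\psi(x),z)+w(x)\ \text{ near $z=1$}.$$
This is possible because $kt(x,-1)<0<kt(\psi(x),1)+\im w(x)$, and because the conditions on $E(x,\cdot)$ are convex. Define
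$$G(\psi_z(x),z)=e^{E(x,z)}F^-(x)$$
on $S_i\times[-1,1]$, and $G=F$ elsewhere. By Lemma \ref{TwistLemma}, $G$ is a smooth function on $M$. It satisfies $YG=\mu G$ for a smooth function $\mu$ with $\im\mu>0$.

The function $G$ vanishes transversely along a nonempty link $L$ of closed orbits of $Y$, and $\theta=\arg G$ satisfies $d\theta(Y)=\im\mu>0$. So $(L,\theta)$ is an open book and (1) holds.

Both the segments of zeros and the maps $\psi$ match the coordinates $(x_1,x_2)$. These therefore extend to first integrals of $Y$ on a solid torus about each component of $L$. There $\omega_Y=dx_1\wedge dx_2$ and $G=(x_1+ix_2)G_0$, where $G_0$ has no zeros and $\arg G_0$ increases along $Y$. Let $n\ge1$ be the degree of $\arg G_0$ on an orbit, and define a coordinate $z\in\R/\Z$ on the solid torus by $\arg G_0=2\pi nz$. This gives (3).
\end{proof}

\section{Proof of the Transversality Theorem}\label{Transversality}

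The theorem reduces to the following statement.

\begin{proposition}\label{SupportProp}
If $Y$ is adapted to $(L,\theta)$, then every contact structure $\eta$ transverse to $Y$ is isotopic to one supported by $(L,\theta)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{TransversalityThm} from Proposition \ref{SupportProp}]
Let $\xi'$ be transverse to $R$. By Lemma \ref{ChartLemma} we may assume that $(R,\xi)$ and $(R,\xi')$ have a common complete system. Proposition \ref{OpenBookProp} gives a regluing $Y$ adapted to an open book. By Lemma \ref{RegluingLemma}, both $\xi$ and $\xi'$ are isotopic to contact structures transverse to $Y$. So, up to isotopy, both are supported by this open book. Contact structures supported by the same open book are isotopic \cite{Gi02}.
\end{proof}

A {\it torsion domain} is an embedded copy of $T^2\times[0,2\pi]$ with the contact structure $\ker(\cos z\,dx-\sin z\,dy)$. Adding Giroux torsion along a torus means inserting such domains. We will use the following result.

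\begin{thm}[Etnyre and Van Horn-Morris \cite{EV}]\label{EVThm}
Let $L$ be the binding of an open book of $M$ with page $\Sigma$, and let $\eta$ be a contact structure to which $L=\partial\Sigma$ is positively transverse. Suppose that $\eta$ is tight on $M-L$ and that $sl(L,\Sigma)=-\chi(\Sigma)$. Then, up to isotopy, either $\eta$ is supported by the open book, or it is obtained from the supported structure by adding Giroux torsion along tori in $M-L$.
\end{thm}

To check tightness and exclude the second alternative, we need four standard facts.
\begin{enumerate}
\item[(a)] A smooth cooriented foliation of a closed oriented 3-manifold with no sphere leaves is a $C^0$-limit of negative contact structures \cite{ET}.
\item[(b)] A weakly convex boundary component of a compact symplectic 4-manifold can be capped off symplectically \cite{El04,Et}.
\item[(c)] If a contact 3-manifold has a weak filling whose symplectic form is exact on the boundary, then it has a strong filling \cite{El04}.
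\item[(d)] A strongly fillable contact 3-manifold is tight \cite{El90} and contains no torsion domain \cite{Ga}.
\end{enumerate}

We first normalize $\eta$ near $L$, in the coordinates of Definition \ref{AdaptedDef}(3). Lift the radii to Legendrian curves and apply a vertical isotopy, as in Lemma \ref{ChartLemma}. This makes $\eta=\ker(dz+f\,d\varphi)$ on a thin solid torus about each component. Choose $\epsilon>0$ with $\epsilon r^2\le f$ there. Replace $f$ by $a\epsilon r^2+(1-a)f$, where $a(r)$ is a nonincreasing cutoff function equal to 1 near $r=0$. The new slope function satisfies the contact condition, and so does its linear interpolation with $f$. Thus, after an isotopy preserving transversality to $Y$, we may assume that
\begin{equation}\label{NormalForm}
\eta=\ker(dz+\epsilon r^2d\varphi)\quad\text{near }L.
\end{equation}

\begin{lemma}\label{FillingLemma}
Let $\eta$ be transverse to $Y$ and satisfy \eqref{NormalForm}. Then every compact subset of $(M-L,\eta)$ has a neighborhood which embeds in a closed, strongly fillable contact 3-manifold.
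\end{lemma}

\begin{proof}
Choose solid tori $D(\rho)\times\R/\Z$ about the components of $L$, disjoint from the compact set and inside the region where \eqref{NormalForm} holds. Replace each of them by $P\times\R/\Z$, where $P$ is a compact oriented surface of large genus whose boundary collar is identified with that of $D(\rho)$. Call the resulting closed manifold $N$. We extend the relevant structures over each new piece.

Extend $Y$ as a positive multiple of $\partial_z$. Choose a 1-form $\lambda$ on $P$ with $d\lambda>0$ and with $\lambda=\frac12r^2d\varphi$ near $\partial P$. Extend $\eta$ as $\ker(dz+2\epsilon\lambda)$, and extend $\omega_Y$ as $d\lambda$. Denote these extensions by $Y_N$, $\eta_N$ and $\omega_N$. Then $\eta_N$ is a contact structure transverse to $Y_N$, and $\omega_N$ is positive on every plane transverse to $Y_N$.

The form $\omega_N$ is exact. Indeed, after adding an exact form, a primitive of $\omega_Y$ equals $\frac12r^2d\varphi+b\,dz$ near each removed solid torus, for some constant $b$. It extends as $\lambda+b\,dz$.

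Next extend the foliation by pages. Near $\partial P\times\R/\Z$ it is the flat connection $d\varphi+2\pi n\,dz=0$, whose holonomy is a translation of $z$. The universal covering group of $PSL_2(\R)$ acts on $\R$, contains the translations, and is perfect. So this translation is a product of commutators in that group. If the genus of $P$ is large enough, the flat connection therefore extends over $P\times\R/\Z$. We obtain a smooth foliation of $N$ transverse to $Y_N$. It has no closed leaves, since $\omega_N$ is exact and positive on the leaves. By (a) there is a negative contact structure $\eta_-$ transverse to $Y_N$.

We now use the construction of \cite{ET}. Choose a 1-form $\gamma$ with $\gamma(Y_N)>0$. For small $\delta>0$ the form $\omega_N+\delta\,d(s\gamma)$ on $[-1,1]\times N$ is symplectic, and it is nondegenerate on $\eta_N$ at $s=1$ and on $\eta_-$ at $s=-1$. It weakly fills $(N,\eta_N)\sqcup(-N,\eta_-)$. Cap off the second component by (b). The form is exact on the remaining boundary, so $(N,\eta_N)$ is strongly fillable by (c).
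\end{proof}

\begin{proof}[Proof of Proposition \ref{SupportProp}]
Assume \eqref{NormalForm}. Overtwisted discs and torsion domains are compact. So by Lemma \ref{FillingLemma} and (d), $(M-L,\eta)$ is tight and contains no torsion domain.

The link $L$ is positively transverse to $\eta$ because it consists of orbits of $Y$. Let $\Sigma$ be a page, perturbed slightly away from $L$ so that its characteristic foliation has nondegenerate singularities. The field $Y$ is positively transverse both to $\eta$ and to $\intr\Sigma$. Hence every singularity is positive. Let $e_\pm$ and $h_\pm$ count the elliptic and hyperbolic singularities of each sign. The usual formulas
$$sl(L,\Sigma)=-(e_+-h_+)+(e_--h_-),\qquad\chi(\Sigma)=(e_+-h_+)+(e_--h_-)$$
give $sl(L,\Sigma)=-\chi(\Sigma)$. Theorem \ref{EVThm} now applies, and its second alternative has been excluded.
\end{proof}

\section{Smoothing and the proof of Theorem \ref{TransferThm}}\label{Smoothing}

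Consider a continuous map between open subsets of 3-manifolds equipped with vector fields. We call it an {\it orbit map} if it sends orbit arcs into orbits and is strictly increasing along them. It is {\it transversally smooth} near a point if the map it induces between small smooth transversals is a diffeomorphism there. Holonomy maps are smooth, so this property propagates along any orbit arc in the domain.

We first recall the classical averaging argument which disposes of the flow direction.

\begin{lemma}\label{AveragingLemma}
A transversally smooth orbit map $h':(M,Y)\to(M_1,X_1)$ is a uniform limit of local diffeomorphisms $g$ for which $dg(Y)$ is a positive multiple of $X_1$.
\end{lemma}

\begin{proof}
Let $\phi_t$ and $\phi^1_t$ be the flows of $Y$ and $X_1$, and fix a small $\delta>0$. Locally there are arbitrarily small continuous functions $s_j$ such that $y\mapsto\phi^1_{s_j(y)}h'(y)$ is smooth. The differences $s_j-s_l$ are smooth. So a partition of unity gives a small function $s$ on $M$ for which $g_0(y)=\phi^1_{s(y)}h'(y)$ is smooth.

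Write $g_0(\phi_ty)=\phi^1_{\tau(y,t)}g_0(y)$, where $\tau$ is smooth and $\tau(y,0)=0$. Since $h'$ is strictly increasing along orbits, $\tau(y,\delta)>0$ for all $y$ if $s$ is small enough. Put
$$g(y)=\phi^1_{a(y)}g_0(y),\qquad a(y)=\frac1\delta\int_0^\delta\tau(y,t)\,dt.$$
The identity $\tau(y,t+u)=\tau(y,t)+\tau(\phi_ty,u)$ gives $dg(Y)=\delta^{-1}\tau(y,\delta)X_1$. Since $g$ induces the same maps on transversals as $h'$, it is a local diffeomorphism. It is close to $h'$ when $\delta$ and $s$ are small.
\end{proof}

In the transverse direction we use the relative smoothing theorem for homeomorphisms of surfaces \cite{Mu,Ha}, in the following form.

\begin{fact}\label{SurfaceFact}
Let $U$ be a surface with two smooth structures which agree near a closed subset $A$, and let $K\subset U$ be compact. There are compactly supported homeomorphisms $\beta$ of $U$, arbitrarily close to the identity, which equal the identity near $A$ and which near $K$ are diffeomorphisms from the first structure to the second.
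\end{fact}

Now let $h$, $X$, $X_1$ and $\xi$ be as in Theorem \ref{TransferThm}. Choose a complete system for $(X,\xi)$ with small charts, and choose $S$ as in Section \ref{Splitting}. Recurrence can prevent $h$ from being smoothed on $M$, but there is no obstruction on the split manifold.

\begin{lemma}\label{SplitSmoothingLemma}
There are a compact set $S'\subset\intr S$ and an injective orbit map $\kappa:(M-S',X)\to(M,X)$, as close to the inclusion as we wish, such that $h\kappa$ is transversally smooth.
\end{lemma}

\begin{proof}
By a {\it tube} we mean an open set $U\times(0,1)\subset M$ in which the curves $\{u\}\times(0,1)$ are a smooth family of orbit arcs with endpoints in $\intr S$. A compactly supported homeomorphism $\beta$ of $U$ defines a map $b$, equal to $\beta\times\mathrm{id}$ in the tube and to the identity elsewhere. This is an injective orbit map away from its {\it jump set}, the compact subset of $\intr S$ formed by the endpoints of the arcs over the support of $\beta$. We construct three such maps $b_1,b_2,b_3$, all close to the identity.

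{\it Double segments.} Take thin disjoint tubes about the double segments. They meet $S$ only near the points where these segments meet $\partial S$. The map $h$ pulls back the transverse smooth structure of $X_1$ to a second smooth structure on their cross-sections. Fact \ref{SurfaceFact} gives $b_1$ such that $hb_1$ is transversally smooth near those points of $\partial S$.

{\it Singular segments.} Remove from $\partial S$ small open arcs about those points, so that $hb_1$ is transversally smooth near the closure of the arcs. Let $K$ be the rest of $\partial S$. The segments through $K$ vary smoothly and have disjoint interiors. Thicken their union to a tube whose cross-section $U$ is a thin neighborhood of $K$ in the levels $z=0$. This tube meets $S$ only in $U$, so it misses the jump set of $b_1$. Hence $hb_1$ defines a second smooth structure on $U$.

Apply Fact \ref{SurfaceFact}, with $A$ the part of $U$ lying in the closure of the removed arcs. We obtain $b_2$ such that $hb_1b_2$ is transversally smooth near all of $\partial S$.

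{\it Sectors.} The interiors of the nonsingular segments form a tube with cross-section $U=S-\Gamma$. It is disjoint from $S$, so $hb_1b_2$ defines a second smooth structure on $U$. A segment starting near $\Gamma$ comes close to $\partial S$. Therefore the two structures agree outside a compact subset of $U$. Fact \ref{SurfaceFact} gives $b_3$ such that $hb_1b_2b_3$ is transversally smooth on the whole tube. Since $b_3$ is the identity near $\partial S$, smoothness there is retained.

Let $S'$ be the union of the three jump sets and put $\kappa=b_1b_2b_3$. Each tube misses its own jump set and the earlier ones, so $\kappa$ is an injective orbit map on $M-S'$. Every segment either meets $\partial S$ or has its interior in the last tube. Hence $h\kappa$ is transversally smooth everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TransferThm}]
Take $\kappa$ as in Lemma \ref{SplitSmoothingLemma}, very close to the inclusion. For $x\in S_i$ and $0<\pm z\le1$ it has the form
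$$\kappa(x,z)=(\kappa^\pm(x),\zeta(x,z)),$$
with $\zeta$ increasing in $z$ and $\zeta(x,-1)<0<\zeta(x,1)$. The maps $\kappa^\pm:S_i\to D(3)$ are injective, since otherwise two vertical arcs would have overlapping images under $\kappa$. They agree near $\partial S_i$, so they have the same image by the Jordan curve theorem. Put
$$\psi=(\kappa^+)^{-1}\kappa^-.$$
This is the identity near $\partial S_i$. It is a diffeomorphism of $S_i$ because $h\kappa$ is transversally smooth on both sides of $S_i$.

By Smale's theorem there is a smooth isotopy $\psi_z$, supported in $\intr S_i$, which equals the identity near $z=-1$ and $\psi$ near $z=1$. Let $Y$ be a regluing of $X$ which equals $X$ outside the sets $S_i\times[-1,1]$ and whose orbits inside them are the curves $z\mapsto(\psi_z(x),z)$. Define $\kappa':M\to M$ to be $\kappa$ outside these sets, and inside them put
$$\kappa'(\psi_z(x),z)=(\kappa^-(x),\zeta'(x,z)).$$
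Here $\zeta'$ is any continuous function, strictly increasing in $z$, which equals $\zeta$ near $\partial S_i$ and satisfies $\zeta'(x,-1)=\zeta(x,-1)$ and $\zeta'(x,1)=\zeta(\psi(x),1)$. Since $\kappa^+\psi=\kappa^-$, the map $\kappa'$ is continuous.

By construction $h\kappa'$ is a transversally smooth orbit map from $(M,Y)$ to $(M_1,X_1)$. It is close to $h$, because $\kappa$ is close to the inclusion and the charts are small. Lemma \ref{AveragingLemma} gives a local diffeomorphism $g$ close to $h$ which takes $Y$ to a positive multiple of $X_1$. It is homotopic to $h$, so it is a covering of degree one, that is, an orientation-preserving diffeomorphism. The homeomorphism group of $M$ is locally contractible \cite{EK}. So $g$ is isotopic to $h$ if all approximations were close enough.

Finally, Lemma \ref{RegluingLemma} gives a diffeomorphism $e$ of $M$, isotopic to the identity, such that $e_*\xi$ is transverse to $Y$. Then $ge$ is isotopic to $h$, and $(ge)_*\xi$ is transverse to $X_1$.
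\end{proof}

\section{Consequences and an example}\label{Consequences}

Theorem \ref{TransversalityThm} can be read as a quantitative stability theorem. We measure the angle between two cooriented planes by the angle between their positive unit normals.

\begin{corollary}\label{AngleCor}
Give $M$ a Riemannian metric for which some Reeb field of $\xi$ is orthogonal to $\xi$. Every contact structure whose angle with $\xi$ is everywhere less than $\pi/2$ is isotopic to $\xi$.
\end{corollary}

\begin{proof}
Such a contact structure is transverse to the Reeb field.
\end{proof}

\begin{ex}
The constant $\pi/2$ cannot be increased. On the flat torus $\R^3/(2\pi\Z)^3$ consider the contact forms $\alpha_n=\cos nz\,dx-\sin nz\,dy$, $n\ge1$. Their kernels are pairwise non-isomorphic, by results of Giroux and Kanda (see \cite{Ka}). The Reeb field of $\alpha_1$ is orthogonal to $\ker\alpha_1$. For $\epsilon>0$ the forms $s\,dz+\epsilon\alpha_n$, $0\le s\le1$, are all contact, so $\ker(dz+\epsilon\alpha_n)$ is isotopic to $\ker\alpha_n$. The cosine of its angle with $\ker\alpha_1$ is at least $-\epsilon$.

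All the structures $\ker(dz+\epsilon\alpha_n)$ are transverse to $\partial_z$. So Theorem \ref{TransversalityThm} also fails if the Reeb field is replaced by an arbitrary volume-preserving transverse field.
\end{ex}

Since transversality is a $C^0$-open condition, Theorem \ref{TransversalityThm} also gives the following.

\begin{corollary}\label{PlaneFieldCor}
If a continuous plane field is transverse to a Reeb field of $\xi$, then all contact structures sufficiently $C^0$-close to it are isotopic to $\xi$.
\end{corollary}

Zung \cite{Zu} showed that every cooriented $C^2$ foliation with no invariant transverse measure is transverse to a Reeb field. For these foliations the corollary recovers Vogel's theorem \cite{Vo} that the approximating contact structure is unique. The corollary itself requires neither differentiability nor integrability of the plane field.

\end{document}
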